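\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,natbib,hyperref}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\eps}{\epsilon}
\newcommand{\PP}[1]{\mathbb{P}\{{#1}\}}
\newcommand{\Yt}{\widetilde{Y}}
\newcommand{\Hcal}{\mathcal{H}}
\newcommand{\Pcal}{\mathcal{P}}
\DeclareMathOperator{\ord}{ord}
\title{A computational threshold for classification\\ with corrupted labels}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A linear classifier in $\R^d$ can be learned in polynomial time when an arbitrary fraction $\rho=O(\log d/d)$ of the labels is corrupted. We prove that, unless $\mathsf{NP}=\mathsf{RP}$, the exponent in this rate cannot be improved, even by fitting a far richer model. For every $\eps>0$ there is a $c>0$ such that, at $\rho=d^{-1+\eps}$, no polynomial-time method is guaranteed to reach $51\%$ accuracy using a ReLU network of depth $d^c$ and width $2^{d^c}$, an algebraic decision tree of depth and degree $d^c$, or any function of $2^{d^c}$ polynomial thresholds of degree $d^c$. This holds even if all corruptions are false negatives. More generally, an efficient method that tolerates corruption level $\rho$ must output predictors of complexity at least $\rho d^{1-o(1)}$, measured by adaptive sign queries. The proof is self-contained and does not use the PCP theorem.
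\end{abstract}

\section{Introduction}
Suppose that a label $Y\in\{\pm1\}$ is determined by the sign of a linear function of the features $X\in\R^d$, and that a fraction $\rho$ of the training labels is recorded incorrectly. Errors that strike uniformly at random do little harm. Indeed, \citet{LB} show that a few of them act as a useful regularizer.

Often, however, the errors depend on the features. A screening test, for instance, may be accurate for most patients but miss the disease in one small subgroup. Statistically this is still a mild problem, since minimizing the number of mistakes on $n$ examples gives misclassification rate $2\rho+O(\sqrt{d/n})$. The difficulty is computational. For general feature distributions, the classical polynomial-time guarantee of \citet{KL} covers only $\rho=O(\log d/d)$. We ask whether an efficient method can tolerate polynomially more corruption, possibly by fitting a nonlinear model such as a deep network.

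\subsection{Setting and notation}
We study triples $(X,Y,\Yt)$ satisfying
\[
X\sim P_X,\qquad
Y=\begin{cases}+1,& w^\top X\geq0,\\-1,& w^\top X<0,\end{cases}
\qquad \PP{\Yt\neq Y}\leq\rho .
\]
The distribution $P_X$, the vector $w$, and the corruption mechanism are otherwise arbitrary. The corruption is \emph{one-sided} if $\PP{Y=-1,\Yt=+1}=0$. A learner receives independent copies of $(X,\Yt)$ and returns a predictor $h:\R^d\to\{\pm1\}$, whose misclassification rate is $\PP{h(X)\neq Y}$. The learner is \emph{efficient} if fitting and evaluating $h$ take time polynomial in $d$ and in the bit length of an example.

We measure a predictor by how it examines its input. Suppose $h(x)$ can be found in $R$ rounds. In each round we choose at most $W$ real polynomials of degree at most $\Delta$, and learn whether each is positive, zero, or negative at $x$. The polynomials may depend in any way on the earlier answers, and $h(x)$ may be any function of all the answers. We then say that $h$ has \emph{complexity} at most
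\[R\cdot(\Delta+\log_2W),\]
where $R,\Delta,W$ are positive integers. The coefficients, and the computation between rounds, are unrestricted. Here are some examples.
\begin{itemize}
\item A linear classifier has complexity $1$. The sign of a polynomial of degree $\Delta$, such as a polynomial kernel machine, has complexity at most $\Delta$.
\item Any function of $W$ such signs has complexity at most $\Delta+\log_2W$. This covers boosting, forests of oblique trees, Euclidean $k$-nearest-neighbor voting, and threshold networks of any depth.
\item A ReLU network with $R$ layers, including the output, and $W$ units per layer has complexity at most $R(1+\log_2W)$. Indeed, given the signs in the earlier layers, the inputs to the next layer are affine in $x$.
\item An algebraic decision tree of depth $R$ and degree $\Delta$ has complexity at most $R\Delta$.
\end{itemize}

\subsection{Summary of questions and results}
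How large can $\rho$ be before efficient learning fails, and how does the answer depend on the model being fitted? Assuming $\mathsf{NP}\neq\mathsf{RP}$, we reach two conclusions.

First, \textbf{the tolerable corruption level is $d^{-1+o(1)}$} for every class of predictors of complexity $d^{o(1)}$ that contains the linear classifiers. One example is the class of ReLU networks of polynomial size and polylogarithmic depth. At $\rho=O(\log d/d)$ any fixed accuracy is attainable. At $\rho=d^{-1+\eps}$, no efficient learner can guarantee a constant advantage over guessing, whatever loss function, regularizer, or optimizer it uses.

Second, \textbf{richer models help at most in proportion to their complexity}. Predictors of complexity $d^\theta$ cannot tolerate $\rho=d^{-1+\theta+\eps}$. For example, a fraction $d^{-0.01}$ of false negatives defeats every efficient method that outputs a polynomial threshold of degree $d^{0.98}$, or a polynomial-size ReLU network of depth $d^{0.97}$.

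These are worst-case statements, and they do not cover all polynomial-time predictors. Sections~\ref{sec:persp} and~\ref{sec:disc} describe the limitations.

\subsection{Prior work}
For \emph{homogeneous noise}, where all labels flip with the same probability, \citet{LB} bound the surrogate risk of the uncorrected estimator. They raise the questions of misclassification rate and of non-homogeneous noise. Convex surrogates can fail for homogeneous noise \citep{LS}, but other efficient algorithms tolerate every $\rho<1/2$ \citep{BFKV}. For \emph{bounded noise}, where the flip probability is at most $\eta<1/2$ at every $x$, the observed label can be predicted efficiently with error close to $\eta$ \citep{DGT}.

For \emph{general noise}, a constant corruption level is tolerable under assumptions on $P_X$, such as log-concavity \citep{ABL} or uniformity on the cube (see arXiv:2612.31815). For arbitrary distributions on the cube, subexponential-time algorithms have recently appeared (arXiv:2612.42369). On the negative side, \citet{ABSS} and \citet{AK} show that the smallest number of training mistakes is hard to approximate. \citet{GR} and \citet{FGKP} prove that beating guessing with a linear classifier is NP-hard at any constant $\rho>0$. At constant $\rho$, this was extended to polynomial thresholds of degree two \citep{DOSW}, to any constant degree \citep{BGS}, and to functions of a constant number of linear classifiers \citep{GS}. Our theorem allows polynomial degree, polynomially many rounds, and exponentially many thresholds, all at nearly the smallest possible $\rho$.

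Under \emph{average-case or cryptographic assumptions}, hardness is known for all efficient predictors \citep{Dan,DKMR,Tie}. The corruption levels in those results are $d^{-o(1)}$, so they are incomparable to ours.

Our reduction passes through the problem of finding a sparse vector in a real subspace; see \citet{HM} and \citet{BGLR}. The hardness of such problems has advanced quickly in 2026, and we claim no priority for that intermediate step or for the case in which $h$ is linear. The idea of recording polynomial evaluations in sparse tables comes from the closest vector reduction of \citet{OAI}. We also adapt the lossless expanders of \citet{GUV}, the determinant argument of \citet{GK}, peeling as in expander codes \citep{SS}, and the recursive low-degree tests of \citet{BS} and \citet{FRI}. Hiding information behind a sequence of scales is in the spirit of the parallel lower bound of \citet{Nem}.

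\section{Main results}

\subsection{Intuition: corruption hides a sparse vector}
Take vectors $a_1,\dots,a_d$ and $\xi$, a random sign $\Yt$, and a very large number $M$. Consider the features
\begin{equation}\label{eq:X}
X=\sum_{i=1}^TM^{T+1-i}g_i\,a_{j_i}+\Yt\xi,
\end{equation}
where the indices $j_i$ and the positive weights $g_i$ are random. The label lies beneath $T$ nuisance terms, each much smaller than the one before.

If $w^\top\xi>0$ and $w$ is orthogonal to almost all of the $a_j$, then $w$ usually cancels every nuisance term and recovers $\Yt$. The rare exceptions are the corrupted labels. Thus a good linear classifier corresponds to a sparse vector $(w^\top a_j)_j$.

Now suppose that no nonzero vector of this form is sparse. A linear query then sees one of the first few nuisance terms, which decides its sign. A polynomial can postpone this by vanishing to high order, but each new term has a fair chance of lowering that order. Each round therefore passes only a limited number of scales, and the predictor never reaches the label. It remains to show that deciding which case holds is NP-hard, with a nearly maximal gap in sparsity.

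\subsection{Results for sign-query predictors}
\subsubsection{Theoretical results}
\begin{theorem}\label{thm:main}
Fix rational numbers $\theta\geq0$ and $\eps>0$ with $\theta+\eps<1$. There is a deterministic polynomial-time algorithm that maps a 3-CNF formula $\varphi$ to a dimension $d\geq|\varphi|$ and a circuit sampling a pair $(X,\Yt)\in\mathbb{Z}^d\times\{\pm1\}$, with the following properties.
\begin{enumerate}
\item[(a)] If $\varphi$ is satisfiable, then $\Yt$ is a one-sided corruption, at level $\rho=d^{-1+\theta+\eps}$, of the label $Y$ given by a linear classifier.
\item[(b)] If $\varphi$ is unsatisfiable, then every predictor $h$ of complexity at most $d^\theta$ satisfies
\[\PP{h(X)\neq\Yt}\geq\tfrac12-\exp(-d^{\eps/4}).\]
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor:main}
Let $\theta,\eps,\rho$ be as above, and assume $\mathsf{NP}\neq\mathsf{RP}$. No efficient learner whose outputs have complexity at most $d^\theta$ achieves $\PP{h(X)\neq Y}\leq\frac12-2\rho$, with probability at least $2/3$, for every distribution with one-sided corruption at level $\rho$.
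\end{corollary}
\begin{proof}
Run such a learner on the distribution in Theorem~\ref{thm:main}. In case (a), with probability at least $2/3$, its output has $\PP{h(X)\neq\Yt}\leq\frac12-\rho$. Since $\rho\geq1/d$, polynomially many fresh examples distinguish this from (b). Hence $\mathsf{NP}\subseteq\mathsf{BPP}$, which implies $\mathsf{NP}=\mathsf{RP}$.
\end{proof}

The matching upper bound is the subsampling method of \citet{KL}. If $\rho=O(\log d/d)$, a sample of size $O(d)$ contains no corrupted label with probability $d^{-O(1)}$. On that event, linear programming is likely to give a linear classifier of any prescribed constant accuracy. Polynomially many repetitions and a validation sample therefore suffice. Taking $\theta$ and $\eps$ small in Corollary~\ref{cor:main} shows that the exponent $-1$ is optimal.

\subsubsection{Proof of Theorem~\ref{thm:main}}
By repeating clauses, we may assume that $|\varphi|$ exceeds any given constant. We begin with the gap in sparsity, which is proved in the Appendix.

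\begin{lemma}\label{lem:gap}
Fix $\gamma\in(0,1)$. A deterministic polynomial-time algorithm maps $\varphi$ to a power of two $d\geq|\varphi|$ and a system of homogeneous integer linear equations, whose solution space $\mathcal{C}\subseteq\R^d$ satisfies the following.
\begin{enumerate}
\item[(a)] If $\varphi$ is satisfiable, $\mathcal{C}$ contains a nonzero vector of nonnegative integers with at most $d^\gamma$ nonzero entries.
\item[(b)] If $\varphi$ is unsatisfiable, every nonzero vector in $\mathcal{C}$ has at least $d^{1-\gamma}$ nonzero entries.
\end{enumerate}
\end{lemma}

Apply the lemma with $\gamma=\eps/4$. If $\mathcal{C}=\{0\}$, then $\varphi$ is unsatisfiable, and we output $X=0$ with a uniform label. Otherwise compute an integer $d\times r$ matrix whose columns form a basis of $\mathcal{C}$. Let $a_1,\dots,a_d\in\mathbb{Z}^r$ be its rows, let $D=\max_j\|a_j\|_\infty$, and put $\xi=\sum_ja_j$. Define
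\[
T=\lceil33d^{\theta+2\gamma}\rceil,\quad G=2^{3d},\quad H=r!\,D^r,\quad U=\big((d+1)(1+GD)\big)^d,\quad M=2HU^4.
\]
Draw $j_1,\dots,j_T\in\{1,\dots,d\}$, $g_1,\dots,g_T\in\{1,\dots,G\}$, and $\Yt\in\{\pm1\}$ uniformly and independently. Define $X$ by~\eqref{eq:X}, with $d-r$ zeros appended. All of these numbers have polynomial bit length. We can ignore the appended coordinates, since setting variables to zero does not raise the degree of a query.

For part (a), choose $w$ so that $(w^\top a_j)_j$ is the vector in Lemma~\ref{lem:gap}(a). Then $w^\top a_j\geq0$ for all $j$, and $w^\top\xi>0$. Hence $\Yt=+1$ implies $Y=+1$. Moreover, $Y=\Yt$ whenever $w^\top a_{j_i}=0$ for all $i$. It follows that
\[\PP{\Yt\neq Y}\leq Td^{\gamma-1}\leq d^{-1+\theta+\eps}.\]

For part (b), we track what happens to a polynomial as we descend one scale. For a nonzero polynomial $Q$, let $\ord(Q)$ be the least total degree of a monomial whose coefficient has the largest absolute value.

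\begin{lemma}\label{lem:order}
Suppose $\varphi$ is unsatisfiable. Let $Q$ be a nonzero real polynomial on $\R^r$ of degree at most $d$, and write $Q'(z)=Q(ga_j+z/M)$. There are at least $d^{1-\gamma}$ \emph{favorable} indices $j$, and for every $j$ at most $d$ \emph{exceptional} values $g\in\{1,\dots,G\}$, such that the following hold whenever $g$ is not exceptional.
\begin{enumerate}
\item[(i)] $\ord(Q')\leq\ord(Q)$.
\item[(ii)] If $j$ is favorable, then either $\ord(Q')<\ord(Q)$, or $Q'$ has constant nonzero sign on the cube $\|z\|_\infty\leq U$.
\end{enumerate}
\end{lemma}
\begin{proof}
We first record a fact about a univariate polynomial $c$ of degree at most $d$. By Lagrange interpolation at any $d+1$ integers in $[1,G]$, its coefficients are bounded by $(d+1)(1+G)^d\leq U$ times its largest absolute value at those integers. Thus, for $b>0$,
\begin{equation}\label{eq:small}
\text{if some coefficient has modulus $\geq b$, then }\#\{g\in\{1,\dots,G\}:|c(g)|<b/U\}\leq d.
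\end{equation}
Next, for every nonzero $v\in\R^r$,
\begin{equation}\label{eq:spread}
\#\{j:|v^\top a_j|\geq\|v\|_\infty/H\}\geq d^{1-\gamma}.
\end{equation}
Otherwise, by Lemma~\ref{lem:gap}(b), the remaining $a_j$ would span $\R^r$. Choose $r$ independent ones. The inverse of the integer matrix they form has entries at most $(r-1)!D^{r-1}$ in modulus, which gives the contradiction $\|v\|_\infty<\|v\|_\infty$.

Scale $Q$ so that its largest coefficient has modulus $1$. Let this be attained at $z^\alpha$, where $|\alpha|=o=\ord(Q)$. Expand
\[Q(ga_j+z)=\sum_\beta c_\beta(g)z^\beta.\]
There are at most $(d+1)^d$ monomials, and $|c_\beta(g)|\leq U$ for $1\leq g\leq G$. The coefficient of $z^\beta$ in $Q'$ is $M^{-|\beta|}c_\beta(g)$. Since $M>HU^2$,
\begin{equation}\label{eq:dom}
|c_\beta(g)|\geq1/(HU)\quad\Longrightarrow\quad\ord(Q')\leq|\beta|.
\end{equation}
As $|c_\alpha(0)|=1$, \eqref{eq:small} gives $|c_\alpha(g)|\geq1/U$ outside $d$ exceptional values. By~\eqref{eq:dom}, this proves (i).

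If $o=0$, call every $j$ favorable. The constant term of $Q'$ then has modulus at least $1/U$. On the cube, the other terms total at most $(d+1)^d\,U\cdot U/M<1/U$, which proves (ii).

If $o\geq1$, obtain $\beta$ by lowering a positive entry of $\alpha$ by one. The coefficient of $g$ in $c_\beta(g)$ is $v^\top a_j$, where $v_l$ is $\beta_l+1$ times the coefficient of $z_lz^\beta$ in $Q$. In particular $\|v\|_\infty\geq1$. Call $j$ favorable if $|v^\top a_j|\geq1/H$; there are enough such indices by~\eqref{eq:spread}. For these $j$, take the exceptional values to be those with $|c_\beta(g)|<1/(HU)$ instead. By~\eqref{eq:small} there are at most $d$ of them, and for all other $g$ we have $\ord(Q')\leq o-1$ by~\eqref{eq:dom}.
\end{proof}

Now let $h$ have parameters with $R(\Delta+\log_2W)\leq d^\theta$. Put
\[L=\lceil32(\Delta+\log_2W)d^{2\gamma}\rceil,\]
so that $RL\leq T$. Let $x_i$ be the sum of the first $i$ nuisance terms in~\eqref{eq:X}. Consider a simulated run of $h$, in which the queries of round $l$ are answered at $x_{lL}$ instead of $X$. Its output is independent of $\Yt$, so it errs with probability exactly $1/2$. We will show that all the simulated answers are correct with high probability.

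Condition on the first $(l-1)L$ pairs $(j_i,g_i)$. This fixes the queries in round $l$ of the simulation. Let $P$ be one of them, which we may assume is nonzero, and define
\[Q_i(z)=P(x_i+M^{T-i}z),\qquad\text{so that}\qquad Q_i(z)=Q_{i-1}(g_ia_{j_i}+z/M).\]
Consider the steps $(l-1)L<i\leq lL$, classified by applying Lemma~\ref{lem:order} to $Q_{i-1}$. Suppose that none is exceptional and that more than $\Delta$ are favorable. The order starts at no more than $\Delta$ and never increases, so it cannot drop at every favorable step. Hence some $Q_i$ in this range has constant sign on the cube. Both $X$ and $x_{lL}$ have the form $x_i+M^{T-i}z$ with $\|z\|_\infty\leq2GD+dD\leq U$. Therefore $P(X)$ and $P(x_{lL})$ have the same sign.

Given the past, each step is favorable with probability at least $d^{-\gamma}$, and exceptional with probability at most $d/G$. Since $\Delta\leq Ld^{-\gamma}/2$, Chernoff's bound shows that the answer for $P$ is wrong with probability at most
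\[\exp(-Ld^{-\gamma}/8)+Ld/G\leq W^{-1}\exp(-4d^\gamma)+Ld/G.\]
Sum over the queries and rounds, using $R\leq d$ and $W\leq2^d$. The simulation differs from the true run with probability at most
\[d\exp(-4d^\gamma)+Td\,4^{-d}\leq\exp(-d^\gamma).\]
This proves (b).\qed

\subsubsection{Another perspective on the restriction}\label{sec:persp}
Some restriction on the predictor is necessary for this construction. We have $X\equiv\Yt\xi\pmod M$, so when $\xi\neq0$ the label can be read from the last digits of $X$. Binary search finds these digits with polynomially many sign queries, though with far more than $d^\theta$ rounds. The theorem says that any much shallower way of recovering the label would certify that $\varphi$ is satisfiable. There are also general obstacles to deriving hardness for unrestricted predictors from NP-hardness alone \citep{ABX}.

\section{Discussion}\label{sec:disc}
The tolerable amount of corruption depends sharply on its mechanism. Efficient algorithms handle any constant rate of homogeneous noise below $1/2$. For errors that depend on the features, we have shown that the limit is $d^{-1+o(1)}$ across linear classifiers, ensembles, low-degree polynomials, and ReLU networks of moderate depth. A better guarantee for these models requires an assumption on the features or on the noise.

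Three questions remain. First, is $\rho=d^{-1+\eps}$ hard for all efficient predictors, under a standard cryptographic assumption? Theorem~\ref{thm:main} does not answer this, but it limits the form that a successful algorithm could take. Second, our examples have polynomially many bits and an exponentially small relative margin, and it would be valuable to treat Boolean features or inverse-polynomial margins. Finally, the argument does not cover transcendental operations, such as sigmoid activations or Gaussian kernels.

\appendix
\section{Additional proofs}
\subsection{Proof of Lemma~\ref{lem:gap}}
We first fix some terminology. A \emph{measure} $\mu$ is a real function on a finite set, possibly with negative values. Its \emph{atoms} are the points where it is nonzero, and $|\mu|$ is their number. Its pushforward under a map $f$ is $(f\mu)(y)=\sum_{z:f(z)=y}\mu(z)$.

A list of maps with a common domain is \emph{$(K,\delta)$-lossless} if, for every set $S$ with $|S|\leq K$, the number of points of $S$ that share their image with another point of $S$ is at most $\delta|S|$ on average over the list. For $\delta<1$ and $|\mu|\leq K$, this gives
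\begin{equation}\label{eq:loss}
\operatorname{avg}_f|f\mu|\geq(1-\delta)|\mu|;\qquad\text{in particular, $\mu=0$ if $f\mu=0$ for every $f$.}
\end{equation}
Losslessness is preserved if we carry along an extra coordinate unchanged, or replace each map by one that determines it. If we compose two lists using independent choices, their parameters $\delta$ add.

A \emph{view} of a finite $\F_2$-vector space $\Omega$ is a linear surjection $\lambda:\Omega\to\lambda(\Omega)$. Write $\lambda\wedge\lambda'$ for the quotient by $\ker\lambda+\ker\lambda'$. Measures on $\lambda(\Omega)$ and $\lambda'(\Omega)$ \emph{agree} if they have the same pushforward to this quotient. Agreement is a system of homogeneous integer linear equations.

A list $\Lambda$ of views is \emph{$K$-sound} if every collection $(x_\lambda)_{\lambda\in\Lambda}$ of pairwise agreeing measures, each with at most $K$ atoms, has the form $x_\lambda=\lambda\mu$ for one measure $\mu$ on $\Omega$ with $|\mu|\leq3K$. We call the $x_\lambda$ \emph{tables}. A list containing the identity is $K$-sound. A $K$-sound list remains so if we add a view that is determined by one of its members.

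We need three lemmas, proved in the following subsections. The first glues sparse measures together.

\begin{lemma}\label{lem:glue}
Let $\mathcal{A},\mathcal{B}$ be nonempty lists of views of $\Omega$. For each $B\in\mathcal{B}$, let $B_1,\dots,B_t$ be views that each determine $B$, and put $B_0=B$. Set $\delta=1/(64t)$, and assume the following.
\begin{enumerate}
\item[(i)] For each $A$, the maps $A(\Omega)\to(A\wedge B)(\Omega)$, indexed by $B$, are $(12K,\delta)$-lossless. For each $B$ and $0\leq j\leq t$, so are the maps $B_j(\Omega)\to(A\wedge B_j)(\Omega)$, indexed by $A$.
\item[(ii)] For each $B$, and any points $q_j\in B_j(\Omega)$, $1\leq j\leq t$, with a common image in $B(\Omega)$, there is a $z\in\Omega$ with this property: for every $A$, if $p\in A(\Omega)$ has the same image as $q_j$ in $(A\wedge B_j)(\Omega)$ for all $j$, then $p=Az$.
\end{enumerate}
Let $\mu_A$ on $A(\Omega)$ and $\nu_{B,j}$ on $B_j(\Omega)$, $1\leq j\leq t$, be measures with at most $3K$ atoms each. Suppose that every $\mu_A$ agrees with every $\nu_{B,j}$, and that its pushforward to each $(A\wedge B)(\Omega)$ has at most $K$ atoms. Then some measure $\mu$ on $\Omega$ with $|\mu|\leq3K$ satisfies $A\mu=\mu_A$ and $B_j\mu=\nu_{B,j}$ for all $A,B,j$.
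\end{lemma}

The second supplies lossless lists. Given a field $F$, let $\Pcal_a^u$ be the space of $u$-tuples of polynomials over $F$ of degree less than $a$.

\begin{lemma}\label{lem:hash}
\emph{(a)} Let $\ell$ and $a\geq16$ be powers of two with $2^\ell\geq\ell^8a^{19}$, and let $F=\F_{2^\ell}$. In time polynomial in $|F|$, one can construct a list $\Hcal_a$ of at most $\ell^8a^{19}$ two-element subsets of $F$ such that, for every $u$, the maps evaluating $\Pcal_a^u$ on these sets are $(|F|,1/(64a))$-lossless.

\emph{(b)} Fix $t$, let $K$ be sufficiently large, and let $1\leq n\leq K$. In time polynomial in $K$, one can construct $\F_2$-spaces $\Gamma,\Sigma$ with $|\Gamma|\leq K^{1+2/t}$ and $n\leq|\Sigma|<2n$, and a list of $(\log K)^{O(t)}$ linear maps $u_y:\Sigma\to\Gamma$, such that the maps $(z_0,z_1)\mapsto z_0+u_y(z_1)$ on $\Gamma\times\Sigma$ are $(12K,1/(64t^2))$-lossless.
\end{lemma}

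The third gives a large gap in sparsity, but with too many unknowns.

\begin{lemma}\label{lem:first}
Fix an integer $t\geq1$. Suppose $|\varphi|\leq N$, where $N$ is a sufficiently large power of two. Put $k=N^{200}$ and $K_1=k^t$. In time polynomial in $N$, one can construct homogeneous integer linear equations in $n\leq K_1^{102}$ unknowns, with solution space $V\subseteq\R^n$, such that the following hold. If $\varphi$ is satisfiable, $V$ contains a nonzero $0/1$ vector with at most $k$ ones. Otherwise every nonzero vector in $V$ has more than $K_1$ nonzero entries.
\end{lemma}

To prove Lemma~\ref{lem:gap}, we describe the tensor power $V^{\otimes t}$ using few unknowns. Take $t=\lceil209/\gamma\rceil$, and apply Lemma~\ref{lem:first} with $N<2|\varphi|$. Apply Lemma~\ref{lem:hash}(b) with $K=\lfloor K_1^t/3\rfloor$, and pad with zeros so that $V\subseteq\R^\Sigma$.

On $\Gamma\times\Sigma^p$, \emph{collapsing} coordinate $i\geq1$ with seed $y$ means adding $u_y(z_i)$ to $z_0$ and deleting $z_i$. Let $\Lambda_p$ consist of all views that collapse all but at most two of the coordinates $1,\dots,p$, with arbitrary seeds.

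We claim that $\Lambda_p$ is $K$-sound for $2\leq p\leq t$. The list $\Lambda_2$ contains the identity. To pass from $p$ to $p+1$, let $A$ collapse coordinate $p+1$, and let $B$ collapse coordinates $1,\dots,p$. For $1\leq j\leq p$, let $B_j$ act like $B$ but leave $z_j$ in place. We apply Lemma~\ref{lem:glue} with $p$ in place of $t$. Condition (i) holds because at most $p$ collapses are composed, and $p/(64t^2)\leq1/(64p)$. For (ii), the $q_j$ specify $z_1,\dots,z_{p+1}$, and their common image specifies $z_0$. A point of $A(\Omega)$ is likewise determined by its images under the views $A\wedge B_j$.

Now take agreeing tables on $\Lambda_{p+1}$ with at most $K$ atoms each. Induction gives the measures $\mu_A$, and the tables of the $B_j$ serve as the $\nu_{B,j}$. The remaining hypotheses hold because $A\wedge B_j$ and $A\wedge B$ belong to the copy of $\Lambda_p$ on $A(\Omega)$. Every view in $\Lambda_{p+1}$ belongs to one of these copies or is determined by some $B_j$. So the glued measure induces all the tables, which proves the claim.

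The unknowns of $\mathcal{C}$ are the entries of the tables for $\Lambda_t$. We require that all tables agree. We also require that, for every table $x$ on $\Gamma\times\Sigma$ that leaves exactly one coordinate in place, each row $x(z_0,\cdot)$ lies in $V$. There are $(\log K)^{O(t^2)}\leq K_1$ tables, so the number of unknowns is at most
\[K_1|\Gamma||\Sigma|^2\leq K_1^{t+208}=:d.\]
Add unknowns constrained to be zero until there are exactly $d$. Note that $d$ is a power of two and is polynomial in $|\varphi|$.

Suppose $\varphi$ is satisfiable, and let $c\in V$ be the vector from Lemma~\ref{lem:first}. Define $\mu(z)=\prod_{i=1}^tc(z_i)$ if $z_0=0$, and $\mu(z)=0$ otherwise. Its pushforwards form a nonzero solution in nonnegative integers, with at most $K_1k^t=K_1^2\leq d^\gamma$ nonzero entries.

Suppose $\varphi$ is unsatisfiable, and consider a solution whose tables each have at most $K$ atoms. It comes from a measure $\mu$ with $|\mu|\leq3K\leq K_1^t$. Contract coordinate $i$ of $\mu$ against any vector in $V^\perp$. The result has at most $3K$ atoms. By the row constraints, it vanishes when all the other $\Sigma$-coordinates are collapsed, whatever the seeds. It is therefore zero by~\eqref{eq:loss}.

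Thus the restriction of $\mu$ to any line parallel to a $\Sigma$-axis lies in $V$. Each such restriction is zero or has more than $K_1$ atoms. By induction on the number of axes, either $\mu=0$ or $|\mu|>K_1^t$. Hence $\mu=0$. Every nonzero solution therefore has more than $K\geq K_1^{t-1}\geq d^{1-\gamma}$ nonzero entries.\qed

\subsection{Proof of Lemma~\ref{lem:glue}}
We remove one global atom at a time, using the following claim.

\medskip\noindent\emph{Claim.} Suppose every $\mu_A$ agrees with every $\nu_{B,j}$, each of these measures has at most $6K$ atoms, and $k=\max_A|\mu_A|>0$. Then there are $z\in\Omega$ and $b\neq0$ such that $\mu_A(Az)=b$ for at least $3/4$ of the views $A$.

\medskip\noindent\emph{Proof of the claim.} Let $\tau_{A,B}$ be the pushforward of $\mu_A$ to $(A\wedge B)(\Omega)$. The pushforwards of $\nu_{B,1},\dots,\nu_{B,t}$ to $B(\Omega)$ all map to $\tau_{A,B}$, for every $A$. By~\eqref{eq:loss}, applied to their differences, they equal a single measure $\nu_{B,0}$. Again by~\eqref{eq:loss},
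\[|\nu_{B,j}|\leq k/(1-\delta)\leq(1+2\delta)k\qquad(0\leq j\leq t).\]
Applying~\eqref{eq:loss} to a $\mu_A$ with $k$ atoms, we can fix $B$ with $|\nu_{B,0}|\geq(1-\delta)k$. One more application gives $\operatorname{avg}_A|\tau_{A,B}|\geq(1-2\delta)k$.

For an atom $q$ of $\nu_{B,0}$, call $(q,A)$ \emph{good} if the image of $q$ is an atom of $\tau_{A,B}$ that has exactly one preimage among the atoms of each of $\mu_A,\nu_{B,0},\dots,\nu_{B,t}$. If a measure $\sigma$ pushes forward to $\tau$, then every atom of $\tau$ has a preimage among the atoms of $\sigma$, and at most $|\sigma|-|\tau|$ have more than one. So, on average over $A$, the number of good $q$ is at least
\[(1-2\delta)k-4\delta(t+2)k.\]
Dividing by $|\nu_{B,0}|\leq(1+2\delta)k$, the fraction of good pairs is at least $1-(4t+12)\delta\geq3/4$. Fix $q$ that is good for at least $3/4$ of the $A$.

For each $j$, some atom $q_j$ of $\nu_{B,j}$ lies above $q$. Goodness for any one $A$ shows that it is unique. Let $z$ be given by (ii) for these $q_j$, and put $b=\nu_{B,0}(q)$.

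Now let $(q,A)$ be good, and let $p$ be the unique atom of $\mu_A$ above the image of $q$. Then $\mu_A(p)=b$. No other atom of $\nu_{B,j}$ has the same image as $q_j$ in $(A\wedge B_j)(\Omega)$, so this image has nonzero mass. By agreement, some atom of $\mu_A$ maps to it. That atom lies above the image of $q$, so it is $p$. Since this holds for every $j$, (ii) gives $p=Az$, and the claim follows.

\medskip
Given $z$ and $b$, subtract the pushforwards of the point mass of weight $b$ at $z$ from all the measures. Agreement is preserved, each measure gains at most one atom, and $\operatorname{avg}_A|\mu_A|$ falls by at least $\frac34-\frac14=\frac12$. Initially $|\mu_A|\leq K/(1-\delta)\leq3K/2$, by~\eqref{eq:loss}. So there can be at most $3K$ such steps, and the bound $6K$ in the claim holds throughout. At the end all the $\mu_A$ vanish, and then all the $\nu_{B,j}$ vanish by~\eqref{eq:loss}. The sum of the subtracted point masses is the required $\mu$.\qed

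\subsection{Proof of Lemma~\ref{lem:hash}}
Both parts rest on one observation. Let $\zeta$ be an injection from a finite set $Z$ into a field. For $z\in Z$ and $0\leq j<s$, let $L_j(\cdot\,;z)$ be a polynomial of degree at most $e$. Suppose that for some integer $h\geq2$ and some point $y_0$,
\[L_j(y_0;z)=\zeta(z)^{h^j}\qquad\text{for all }j,z.\]
Then, as $y$ ranges over any $q$ distinct field elements,
\begin{equation}\label{eq:det}
\text{the maps }z\mapsto\big(L_j(y;z)\big)_{j<s}\text{ are }(h^s,\,2she/q)\text{-lossless.}
\end{equation}
To see this, take $S\subseteq Z$ with $|S|\leq h^s$. Form the square matrix with entries $\prod_jL_j(y;z)^{i_j}$, where $z\in S$, $0\leq i<|S|$, and $i=\sum_ji_jh^j$ in base $h$. At $y=y_0$ this is a Vandermonde matrix. Its determinant is therefore a nonzero polynomial in $y$, of degree at most $|S|she$. If the image of $S$ at $y$ has $m_y$ points, then the matrix has rank at most $m_y$ there, so the determinant vanishes to order at least $|S|-m_y$. Thus $\sum_y(|S|-m_y)\leq|S|she$. At most $2(|S|-m_y)$ points share their image at $y$, which proves~\eqref{eq:det}.

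\medskip\noindent\emph{Part (a).} Let $h$ be the least number of the form $2^{2^i}$ that is at least $128\ell^2a^3$. Then $h^2\leq\ell^8a^{19}\leq|F|$. As $\ell$ is a power of two, $\F_{h^2}\subseteq F$ and $|F|=h^s$ for an integer $s\leq\ell$.

Let $E$ be the extension of $F$ of degree $a$, and let $\beta$ generate $E$ as a field over $\F_2$. The elements $\beta^{h^{-j}}$, $0\leq j<s$, obtained by inverting the Frobenius map, each generate $E$ over $F$. They are pairwise nonconjugate over $F$. The Chinese remainder theorem therefore gives a polynomial $\alpha$ over $F$, of degree less than $sa$, with
\[\alpha(\beta^{h^{-j}})=\beta\qquad(0\leq j<s).\]
Let $\Hcal_a$ consist of the sets $\{\alpha(y),\alpha(y^h)\}$ for $y\in\F_{h^2}$, adding another point of $F$ if the two coincide. The construction takes deterministic polynomial time, by standard algorithms for fields of characteristic two \citep{Sho}.

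Fix $u$, and choose $\omega_1,\dots,\omega_u$ in an extension of $E$ that are linearly independent over $E$. For $f\in\Pcal_a^u$, put $\zeta(f)=\sum_l\omega_lf_l(\beta)$. This map is injective. Let $L_j(\cdot\,;f)$ be obtained from the polynomial $\sum_l\omega_l\,(f_l\circ\alpha)$ by raising every coefficient to the power $h^j$. It has degree less than $sa^2$, and
\[L_j(y;f)=\Big(\sum_l\omega_lf_l\big(\alpha(y^{h^{-j}})\big)\Big)^{h^j}.\]
In particular $L_j(\beta;f)=\zeta(f)^{h^j}$. For $y\in\F_{h^2}$ we have $y^{h^{-j}}\in\{y,y^h\}$, so the values of $f$ on the corresponding set in $\Hcal_a$ determine every $L_j(y;f)$. By~\eqref{eq:det} with $q=h^2$, the evaluation maps are $(|F|,\delta)$-lossless with $\delta=2s^2a^2/h\leq1/(64a)$.

\medskip\noindent\emph{Part (b).} Let $g$ be a power of two in $[(\log K)^3,2(\log K)^3)$, and put $h=g^t$ and $q=g^{t+1}$. Let $s$ and $e$ be the least integers with $h^s\geq12K$ and $q^e\geq4nq^{s+1}$. Both are $O(\log K)$.

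Let $E=\F_q(y_0)$ have degree $e$ over $\F_q$; its size is polynomial in $K$. For $z\in E$, let $L_j(\cdot\,;z)$ be the polynomial over $\F_q$ of degree less than $e$ whose value at $y_0$ is $z^{h^j}$. For $y\in\F_q$, the map $f_y(z)=(L_j(y;z))_{j<s}\in\F_q^s$ is $\F_2$-linear. By~\eqref{eq:det}, these maps are $(12K,2se/g)$-lossless, and $2se/g\leq1/(64t^2)$ for large $K$.

At most $q^{s+1}$ nonzero $\F_2$-linear functionals on $E$ factor through some $f_y$. Each is nonzero on half of $E$. Choose elements of $E$ greedily, each detecting at least half of the functionals that vanish on all earlier choices. After at most $1+\log_2q^{s+1}$ choices, no functional remains. The span $\Gamma$ of these elements then satisfies $f_y(\Gamma)=f_y(E)$ for all $y$, and
\[|\Gamma|\leq2q^{s+1}\leq2q(12Kh)^{1+1/t}\leq K^{1+2/t}.\]
By the choice of $e$, there is a subspace $\Sigma$ with $\Sigma\cap\Gamma=\{0\}$ and $n\leq|\Sigma|<2n$. Choose linear maps $u_y:\Sigma\to\Gamma$ with $f_y\circ u_y=f_y$ on $\Sigma$. Then $z_0+u_y(z_1)$ determines $f_y(z_0+z_1)$. Since $(z_0,z_1)\mapsto z_0+z_1$ is injective, this proves (b).\qed

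\subsection{Proof of Lemma~\ref{lem:first}}
Let $\ell$ be the least power of two with $2^\ell\geq12K_1$, and let $F=\F_{2^\ell}$. Then $|F|\leq(12K_1)^2$ and $\ell=O(\log N)$, so Lemma~\ref{lem:hash}(a) applies to all powers of two $a$ with $16\leq a\leq N^2$. In this proof ``sound'' means $K_1$-sound, and a \emph{query} is a nonempty subset of $F$ with at most five points.

\medskip\noindent\emph{Step 1: a product rule.} Let $\Omega$ be the space of $v$-tuples of polynomials in $(x,y)$, of degree less than $a'$ in $x$ and less than $a$ in $y$, where $2\leq a'\leq a$. For $S\in\Hcal_a$, let the view $A_S$ substitute the points of $S$ for $x$. For a query $\psi$, let $B_\psi$ substitute the points of $\psi$ for $y$. By interpolation, these map onto $\Pcal_a^{2v}$ and $\Pcal_{a'}^{v|\psi|}$, respectively. They act on different tensor factors, so $A_S\wedge B_\psi$ is evaluation on the grid $S\times\psi$.

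Fix distinct $y_1,\dots,y_a\in F$. Let $\Psi$ be a list of queries containing the \emph{standard queries} $S\cup\{y_j\}$, for all $S\in\Hcal_a$ and $1\leq j\leq a$. Suppose that we have
\begin{itemize}
\item for each $S\in\Hcal_a$, a sound list on $A_S(\Omega)$ that includes evaluation on every $\psi\in\Psi$;
\item for each $\psi\in\Psi$, a sound list on $B_\psi(\Omega)$ that includes evaluation on every $S\in\Hcal_a$.
\end{itemize}
Then the union of these lists, regarded as views of $\Omega$, is sound.

Indeed, agreeing tables with at most $K_1$ atoms each give measures $\mu_S$ on $A_S(\Omega)$ and $\nu_\psi$ on $B_\psi(\Omega)$, with at most $3K_1$ atoms each. Both push forward to the table of the grid $S\times\psi$, so they agree. Apply Lemma~\ref{lem:glue} with $a$ in place of $t$. Take $\mathcal{A}=(A_S)$ and $\mathcal{B}=(B_S)$, where the $j$th refinement of $B_S$ is $B_{S\cup\{y_j\}}$. Condition (i) is Lemma~\ref{lem:hash}(a), and (ii) follows by interpolation at $y_1,\dots,y_a$. We obtain $\mu$ with $|\mu|\leq3K_1$ and $A_S\mu=\mu_S$ for all $S$. For any $\psi\in\Psi$, the measure $\nu_\psi-B_\psi\mu$ has at most $6K_1$ atoms and vanishes under evaluation on every $S$. It is zero by~\eqref{eq:loss}, so $\mu$ induces all the tables.

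\medskip\noindent\emph{Step 2: recursion on the degree.} Put $b_i=16^{2^i}$. For $b_i\leq N^2$ and any list $\Phi$ of $m$ queries, we construct a sound list on $\Pcal_{b_i}^2$ that includes evaluation on each query in $\Phi$. It will have at most $C_i(m+1)$ views, each taking at most $|F|^{50}$ values, where
\[C_0=1,\qquad C_{i+1}=\ell^{32}b_i^{80}C_i.\]
For $i=0$, take the identity and the requested evaluations. Now assume the construction for $a=b_i$, and put $q=|\Hcal_a|$.

We first extend it to $\Pcal_a^u$, for $2\leq u\leq10$. Identify $(f_1,\dots,f_u)$ with $\sum_lx^{l-1}f_l(y)$. Apply Step 1 with $v=1$, $a'=u$, and $\Psi$ consisting of $\Phi$ and the standard queries. On $A_S(\Omega)=\Pcal_a^2$, use the inductive construction. On $B_\psi(\Omega)$, which has at most $|F|^{50}$ elements, use the identity and the $q$ required evaluations. These identities provide the evaluations on $\Phi$. Since $|\Psi|\leq aq(m+1)$, the number of views is at most
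\[qC_i(|\Psi|+1)+|\Psi|(q+1)\leq C'(m+1),\qquad C'=4aq^2C_i.\]

We next pass to degree $a^2=b_{i+1}$. Each polynomial $f$ of degree less than $a^2$ can be written uniquely as $\hat f(x,x^a)$, where $\hat f$ has degree less than $a$ in each variable. For $\phi\in\Phi$, put $\phi^a=\{x^a:x\in\phi\}$. Apply Step 1 with $v=2$, $a'=a$, and $\Psi$ consisting of the $\phi^a$ and the standard queries. Every space $A_S(\Omega)$ or $B_\psi(\Omega)$ is of the form $\Pcal_a^u$ with $2\leq u\leq10$, so the previous paragraph supplies its list.

On $B_{\phi^a}(\Omega)$, also request evaluation on $\phi$. The resulting view gives $\hat f$ on $\phi\times\phi^a$, and thus determines $f$ on $\phi$. We may therefore add evaluation on $\phi$ to the list. The number of views is at most
\[qC'(|\Psi|+1)+|\Psi|C'(q+2)+m\leq24a^2q^4C_i(m+1)\leq C_{i+1}(m+1),\]
using $q\leq\ell^8a^{19}$. This completes the induction.

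\medskip\noindent\emph{Step 3: encoding the formula.} Let $b=b_I$ be the first $b_i$ that is at least $N$. Then $b\leq N^2$, $I=O(\log\log N)$, and
\[C_I\leq\ell^{32I}b^{80}\leq N^{160+o(1)}.\]
Assign distinct points of $F$ to the variables of $\varphi$. For each clause and each $S\in\Hcal_b$, form the query consisting of $S$ and the points of that clause's variables. There are at most $N^{39+o(1)}$ queries. Step 2 therefore gives a sound list on $\Pcal_b^2$ with at most $N^{200}=k$ views.

The unknowns are the entries of the corresponding tables, so there are at most $k|F|^{50}\leq K_1^{102}$ of them. We require that all tables agree. In the table of each clause query, we also set an entry to zero unless the values of the first polynomial form a $0/1$ assignment satisfying that clause. Every view is an explicit linear map, so this system can be written down in polynomial time.

If $\varphi$ is satisfiable, let $f_1$ interpolate a satisfying assignment. The pushforwards of the unit mass at $(f_1,0)$ give a $0/1$ solution with exactly one nonzero entry per table.

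Conversely, suppose a nonzero solution has at most $K_1$ nonzero entries. By soundness it comes from a nonzero measure $\mu$ on $\Pcal_b^2$ with $|\mu|\leq3K_1$. By Lemma~\ref{lem:hash}(a), there are $S\in\Hcal_b$ and an atom $f=(f_1,f_2)$ whose values on $S$ differ from those of every other atom. For each clause, consider the query formed with this $S$. Its table has the nonzero entry $\mu(f)$ at the values of $f$, so $f_1$ satisfies that clause. Hence $\varphi$ is satisfiable.\qed

\end{document}
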